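# Any 2s Fourier samples suffice in polynomial time: an algorithmic Chebotarëv theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Candès, Romberg and Tao observed that an $s$-sparse signal of prime length is determined by any $2s$ of its Fourier coefficients. Their decoder is exhaustive search. We give a deterministic polynomial-time algorithm that works for every set of frequencies and every complex signal. With $2s+2t$ samples it also corrects $t$ arbitrary errors. At prime-power length it works for every set of $2s+2t$ frequencies for which recovery is possible at all. Like the ProSparse method, it applies Prony's algorithm to a clean window of consecutive samples. Our data need not contain such a window, so we construct one, a $p$-adic digit at a time.

## 1. Introduction

Let $N\ge 3$ be a power of a prime $p$, and put $\zeta=e^{2\pi\sqrt{-1}/N}$. For $x\in\mathbb C^N$ write $\hat x(n)=\sum_{j=0}^{N-1}x_j\zeta^{nj}$. Fix a set $\Omega\subseteq\{0,\dots,N-1\}$ of $m\ge1$ frequencies, and put
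$$F=(\zeta^{nj})_{n\in\Omega,\;0\le j<N},\qquad A=[\,F\mid I_m\,].$$
For $u=(x,e)$, the vector $Au=Fx+e$ consists of the samples of $\hat x$ on $\Omega$, corrupted by $e$. We call $u$ *$(s,t)$-sparse* if $\|x\|_0\le s$ and $\|e\|_0\le t$. Here $\|\cdot\|_0$ counts nonzero entries, and $\|\cdot\|$ is the Euclidean norm.

When $N$ is prime, Chebotarëv's theorem says that all minors of the Fourier matrix are nonzero [20]. Candès, Romberg and Tao [3, Theorem 1.1] deduce that $Fx$ determines $x$ whenever $\|x\|_0\le m/2$, for every $\Omega$. They describe the exhaustive-search decoder as infeasible, and remark that it is not clear how to make it robust. They then turn to random $\Omega$ and $\ell_1$ minimization, at the cost of a logarithmic factor. We answer the question this leaves: can the original theorem be realized in polynomial time?

### Previous results

To our knowledge, the best polynomial-time guarantees were the following.

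* **Structured $\Omega$.** Prony's method recovers $x$ if $\Omega$ contains an arithmetic progression of length $2s$ whose difference is prime to $N$.
* **Random $\Omega$.** With high probability, $\ell_1$ minimization recovers a fixed signal from $O(s\log N)$ samples [3], and all signals from $O(s\log^2 s\log N)$ samples [9].
* **Arbitrary $\Omega$.** Efficient recovery is guaranteed under the Donoho–Stark condition $2s(N-m)<N$ [4]. This is vacuous for $m\le N/2$.
* **Corrupted samples.** When all $N$ samples are given, ProSparse finds the $(s,t)$-sparse representations if $st<N/2$ [5]. Lu, Oñativia and Dragotti [16] determine its average-case threshold, which is better by a logarithmic factor. For prime $N$, uniqueness holds in the much larger range $s+t\le N/2$ [20].

The optimal count $2s+2t$ was attained efficiently for specially designed measurement matrices [11]. There are also arithmetic methods for integer-valued signals [15, 19].

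### New results

Our algorithms are deterministic. Their input is $N$, $\Omega$, a vector $y$ and a noise bound $\eta\ge0$. "Polynomial time" holds in both of the following models.

* **Bit model.** The entries of $y$ lie in $\mathbb Q(\sqrt{-1})$ and $\eta\in\mathbb Q$. The time is polynomial in $N$ and the input length.
* **Real model.** The inputs $y$ and $\eta$ are arbitrary. The algorithm uses $N^{O(1)}$ real arithmetic operations and comparisons, with $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$ available as constants.

In both models the unknown $u$ is an arbitrary complex vector with the stated sparsity. Below, $\Gamma=2^{O(m^2N^2)}$ is an explicit number depending only on $m$ and $N$.

**Theorem 1.** Let $N$ be prime and $\Omega$ arbitrary. Suppose that $\|y-Au\|\le\eta$ for some $u$ with $\|u\|_0\le m/2$. In polynomial time one can compute $u'$ such that
$$\operatorname{supp}u'\subseteq\operatorname{supp}u,\qquad \|u'-u\|\le\Gamma\eta. \tag{1}$$
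In particular, $u'=u$ when $\eta=0$.

**Theorem 2.** Let $N$ be a prime power, and let $s\ge1$ and $t\ge0$ be given with $m=2s+2t$. Suppose that $A$ is injective on $(s,t)$-sparse vectors. If $\|y-Au\|\le\eta$ for an $(s,t)$-sparse $u$, then a vector $u'$ satisfying (1) can be computed in polynomial time.

For example, Theorem 2 applies with $t=0$ when $N$ and $m$ are powers of two and $\Omega$ is any complete set of residues modulo $m$.

The third result goes past the uniqueness threshold. Unlike Theorems 1 and 2, it relies on a recent preprint on Reed–Solomon list decoding [10], quoted in Section 6.

**Theorem 3.** Fix $\varepsilon\in(0,1)$. Let $N=p$ be prime and $\Omega$ arbitrary. In polynomial time, with exponent depending on $\varepsilon$, one can compute a list with the following property. For every $u$ with $\|u\|_0\le m-\varepsilon p$ and $\|y-Au\|\le\eta$, some listed $u'$ satisfies (1).

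Taking $\eta=0$ and $N=p$ gives three consequences.

1. Every sum of $s$ sinusoids and $t$ spikes with $s+t\le p/2$ can be separated in polynomial time. For $s=t$, this raises the worst-case guarantee from order $\sqrt p$ to $p/4$.
2. The sparsest solution of $Fx=y$, or of $Au=y$, can be approximated within $\varepsilon p$ nonzero entries. Indeed, Theorem 3 finds an optimal solution unless the optimum exceeds $m-\varepsilon p$, and any $m$ columns give a solution. For spikes and sines ($m=p$) this is a polynomial-time approximation scheme.
3. A complex polynomial of degree less than $p$ with at most $s$ terms can be interpolated from its values at any $2s+2t$ distinct $p$th roots of unity, even if $t$ values are wrong. The algorithms of [12, 13] use order $st$ values. They do, however, work over general fields and for very large degrees, whereas our time is polynomial in $p$.

The algorithms need polynomially many bits of precision, so these are complexity results rather than practical methods. Section 7 shows that exponential amplification of noise is unavoidable for arbitrary $\Omega$.

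### Method and credit

ProSparse [5, 16] finds a clean window of $2s$ consecutive samples, extends it by Prony's method, subtracts the result, and reads off the spikes. By [16], if a random constant fraction of positions is unusable, the longest window has length only $O(\log N)$.

We use the fact that $\zeta$ is $p$-adically close to $1$. In that metric, polynomial interpolation from scattered samples approximates a consecutive window. Each ProSparse-like round then improves the approximation by one digit (Section 3). This requires exact algebraic data. In Section 4 we replace arbitrary complex data by algebraic data with the same sparse supports.

Reduction modulo $\zeta-1$ is the classical tool for proving Chebotarëv's theorem [7, 20]. Digit-by-digit decoding is a form of Hensel lifting; compare [18, 19]. Section 4 adapts the rounding technique of Frank and Tardos [6] to cyclotomic fields. The tree count in Section 6 follows an idea of Gopalan, Guruswami and Raghavendra [8].

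## 2. Preliminaries

**Cyclotomic arithmetic.** Put $K=\mathbb Q(\zeta)$, $\mathcal O=\mathbb Z[\zeta]$, $\varphi=[K:\mathbb Q]<N$ and $\lambda=\zeta-1$. It is standard [21, Chapters 1–2] that $\mathcal O$ is the ring of integers, $p\mathcal O=\lambda^\varphi\mathcal O$ and $\mathcal O/\lambda=\mathbb F_p$.

Let $v$ be the $\lambda$-adic valuation, so that $v(\lambda)=1$ and $v(\alpha)=v_p(\operatorname{Norm}\alpha)$. The valuation of a vector is the least valuation of its entries. Put $R=\{\alpha\in K:v(\alpha)\ge0\}$. A bar denotes the reduction $R\to\mathbb F_p$.

For rational $c_i$,
$$v\Big(\sum_{i<\varphi}c_i\lambda^i\Big)=\min_i\big(\varphi\,v_p(c_i)+i\big).$$
Hence valuations, reduction modulo $\lambda^L$, and arithmetic in $R/\lambda^L$ take time polynomial in $N$, $L$ and the input length. Linear systems over $R/\lambda^L$ are solved by elimination, always pivoting on an entry of least valuation, since such an entry divides all the others.

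Linear algebra over $K$ or $K(\sqrt{-1})$ reduces to rational linear algebra of polynomial size. Real elements of these fields can be approximated and compared in polynomial time, because the norm gives an exponential lower bound on a nonzero element.

**Reed–Solomon codes.** For $X\subseteq\mathbb F_p$, let $\mathrm{RS}(X,k)$ consist of the evaluations on $X$ of polynomials of degree less than $k$. Its nonzero words have weight greater than $|X|-k$. Up to $(|X|-k)/2$ errors can be found from their syndrome in polynomial time. The dual of $\mathrm{RS}(\mathbb F_p,k)$ is $\mathrm{RS}(\mathbb F_p,p-k)$.

**Regular sets.** Let
$$P=\Big(\tbinom nk\Big)_{n\in\Omega,\;0\le k<m},\qquad\text{so that}\qquad \det P=\pm\frac{\prod_{n<n'\text{ in }\Omega}(n'-n)}{\prod_{k<m}k!}. \tag{2}$$
Call $\Omega$ *regular* if $p\nmid\det P$, and *separated* if its elements are distinct modulo $p$. Separated sets are regular by (2). If $N=p$, every set is separated.

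## 3. Constructing a clean window

Throughout this section $\Omega$ is regular, so $P^{-1}$ has entries in $R$. Put
$$z_j=\frac{\zeta^j-1}{\lambda}=1+\zeta+\dots+\zeta^{j-1}\in\mathcal O,\qquad\text{so that }\ \bar z_j=j\bmod p.$$
The *moments* of $x\in K^N$ are $\mu_k=\sum_jx_jz_j^k$ for $k\ge0$, with $0^0=1$. Expanding $\zeta^{nj}=(1+\lambda z_j)^n$ gives
$$\hat x(n)=\sum_{k=0}^{n}\binom nk\lambda^k\mu_k. \tag{3}$$
Thus knowing $\mu_0,\dots,\mu_{d-1}$ is equivalent to knowing the window $\hat x(0),\dots,\hat x(d-1)$.

A polynomial $\sum_lc_lX^l$ *annihilates* a sequence $\mu$ if $\sum_lc_l\mu_{k+l}=0$ for all $k\ge0$. If $x$ has support $S$ and $|S|\le r$, its moments are annihilated by
$$X^{r-|S|}\prod_{j\in S}(X-z_j), \tag{4}$$
which is monic of degree $r$ with coefficients in $R$.

Fix $0\le d\le m$. With rows indexed by $0\le k<m$, define
$$T=\operatorname{diag}\big(\lambda^{-\min(k,d)}\big)\,P^{-1}.$$
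Let $G$ consist of rows $d,\dots,m-1$ of $\bar P^{-1}$. The kernel of $G$ is spanned by the first $d$ columns of $\bar P$. So if $\Omega$ is separated, then $\ker G=\mathrm{RS}(\Omega,d)$.

**Lemma 4.** There are linear forms $E_k$ in $(\mu_0,\dots,\mu_{N-1},f)$, with coefficients in $R$ computable in polynomial time, such that the following holds. For all $x\in K^N$ and $f\in K^\Omega$, the vector $h=T(Fx+\lambda^df)$ satisfies
$$h_k=\mu_k+\lambda E_k\qquad(0\le k<d), \tag{5}$$
$$h_k=(P^{-1}f)_k+\lambda^{k-d}\mu_k+\lambda E_k\qquad(d\le k<m). \tag{6}$$

*Proof.* Put $c_{kl}=\sum_{n\in\Omega}(P^{-1})_{kn}\binom nl\in R$. By (3),
$$\big(P^{-1}(Fx+\lambda^df)\big)_k=\lambda^k\mu_k+\sum_{l=m}^{N-1}c_{kl}\lambda^l\mu_l+\lambda^d(P^{-1}f)_k.$$
Divide by $\lambda^{\min(k,d)}$. Every term of the middle sum keeps a factor $\lambda$, because $l\ge m>k$. So does the last term when $k<d$. ∎

**Lemma 5.** In Lemma 4, suppose that $\|x\|_0\le d$ and $\|f\|_0\le m-d$. Suppose also that $f=0$ or $\Omega$ is separated. Then $v(h)=\min\{v(\mu),v(f)\}$.

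*Proof.* We may assume $(x,f)\ne0$. The minimum is then finite, because $v(\mu)\ge v(x)$ and $\mu$ determines $x$ by (3). Scale so that the minimum is $0$. Then $h\in R^m$.

Suppose $\bar h=0$. By (5), $\bar\mu_k=0$ for $k<d$. By (4) with $r=d$, it follows that $\bar\mu_k=0$ for all $k$. Hence $\bar f\ne0$, and $\Omega$ is separated. Now (6) gives $G\bar f=0$. This is impossible, since nonzero words of $\mathrm{RS}(\Omega,d)$ have weight greater than $m-d$. ∎

**Corollary 6.** If $\Omega$ is regular, any $m$ columns of $F$ are linearly independent over $\mathbb C$. If $\Omega$ is separated, the same holds for $A$.

*Proof.* It suffices to prove independence over $K$. Apply Lemma 5 with $d$ equal to the number of chosen columns that belong to $F$. ∎

Corollary 6 is known [1, 17, 20]. The next proposition makes it algorithmic.

**Proposition 7.** Let $\Omega$ be regular and $2s+2t\le m$. Suppose that $t=0$ or $\Omega$ is separated. Given $Y\in\mathcal O^m$, one can find an $(s,t)$-sparse solution of $Au=Y$, or report that none exists, in time polynomial in $N$ and the bit length of $Y$.

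*Proof.* Suppose a solution $u$ exists. Its entries lie in $K$, by Corollary 6. Take $d=2s$ and write $u=(\lambda^{-d}x,f)$, so that $\lambda^dY=Fx+\lambda^df$. The known vector $h=T\lambda^dY$ lies in $R^m$. By Lemma 5, all moments $\mu_k$ of $x$ and all entries of $f$ lie in $R$.

Assume we know $\mu_0,\dots,\mu_{N-1}$ and $f$ modulo $\lambda^i$. For $i=0$ this is no assumption. We compute them modulo $\lambda^{i+1}$ in three steps.

*Step 1: the window.* Each $\lambda E_k$ is known modulo $\lambda^{i+1}$. So (5) gives $\mu_0,\dots,\mu_{2s-1}$ modulo $\lambda^{i+1}$.

*Step 2: Prony extension.* Over $R/\lambda^{i+1}$, find any solution $c_0,\dots,c_{s-1}$ of
$$\mu_{k+s}+\sum_{l<s}c_l\mu_{k+l}=0\qquad(0\le k<s).$$
A solution exists, namely the coefficients of the polynomial $\chi$ given by (4) with $r=s$. Put $\tilde\chi=X^s+\sum_lc_lX^l$. Extend the window to the sequence $\tilde\mu$ annihilated by $\tilde\chi$.

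Over $R/\lambda^{i+1}$, the difference $\mu-\tilde\mu$ is annihilated by $\chi\tilde\chi$, which is monic of degree $2s$. Its first $2s$ terms vanish, so it vanishes identically. We thus obtain $\mu_0,\dots,\mu_{N-1}$ modulo $\lambda^{i+1}$.

*Step 3: the spikes.* If $t=0$, then $f=0$. Otherwise, (6) now gives $(P^{-1}f)_k$ modulo $\lambda^{i+1}$ for all $k\ge d$. Choose $f^\circ\equiv f\pmod{\lambda^i}$, taking $f^\circ_n=0$ whenever $f_n\equiv0\pmod{\lambda^i}$. Then $g=(f-f^\circ)/\lambda^i$ lies in $R^\Omega$ and is supported in $\operatorname{supp}f$. We know $G\bar g$, and $\|\bar g\|_0\le t\le(m-d)/2$. Reed–Solomon decoding gives $\bar g$, and hence $f$ modulo $\lambda^{i+1}$.

*Termination.* Let $\Lambda$ be one plus the sum of the absolute values of all integer coordinates of $Y$ in the basis $1,\zeta,\dots,\zeta^{\varphi-1}$. By Cramer's rule, a nonzero entry of $u$ equals $\alpha/\beta$ with $\alpha,\beta\in\mathcal O$, where every conjugate of $\alpha$ has modulus at most $m!\,\Lambda$. Its valuation is therefore at most
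$$v(\alpha)\le\log_2|\operatorname{Norm}\alpha|\le N\log_2(m!\,\Lambda).$$
Also $v(N)\le N\log_2N$ and $d\le N$. So the nonzero entries of $Nx$ and of $f$ have valuation less than
$$L=1+\lceil N\log_2(2N\,m!\,\Lambda)\rceil.$$

After $L$ rounds we know $f$ modulo $\lambda^L$. By (3) we also know $Nx_j=\sum_{n<N}\zeta^{-nj}\hat x(n)$ modulo $\lambda^L$. This reveals $\operatorname{supp}u$. Solve $Au=Y$ on that support and check that the result is $(s,t)$-sparse.

On any input the procedure stops after at most $L$ rounds. If a step or the final check fails, there is no solution. ∎

## 4. From complex data to exact data

A complex number known to finite precision has no $\lambda$-adic digits, so Proposition 7 cannot be applied to $y$ directly. Call a subspace of $\mathbb C^m$ a *flat* if it is spanned by some columns of $A$. Put
$$M=m!,\quad D=mN,\quad\delta=\frac1{5mM},\quad Q=2^{D^2}\delta^{-D},\quad\theta=\frac\delta Q,\quad C=\frac{\sqrt{2m}}\theta.$$

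**Proposition 8.** Given $y$ and $\eta$, one can compute in polynomial time a vector $Y\in\mathcal O^m$ of bit length $N^{O(1)}$ such that, for every flat $U$,
$$\operatorname{dist}(y,U)\le\eta\ \Longrightarrow\ Y\in U\ \Longrightarrow\ \operatorname{dist}(y,U)\le C\eta.$$

We use two facts. First, every flat is the common zero set of linear forms
$$b(r)=\sum_{n\in\Omega}\ \sum_{l\in\mathbb Z/N}b_{n,l}\,\zeta^lr_n,\qquad b_{n,l}\in\mathbb Z,\quad\sum_{n,l}|b_{n,l}|\le M. \tag{7}$$
To see this for a flat of dimension $k<m$, append $r$ to a basis of $k$ columns of $A$ and take all minors of order $k+1$. Each is a sum of at most $m!$ terms $\pm\zeta^lr_n$. The flat $\mathbb C^m$ needs no equations.

Second, we use simultaneous Diophantine approximation [14, Proposition 1.39]. Given rationals $w_1,\dots,w_D$ and a rational $0<\delta<1$, one can find in polynomial time integers $q,a_1,\dots,a_D$ with $|a_i-qw_i|\le\delta$ and $1\le q\le2^{D(D+1)/4}\delta^{-D}$.

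**Lemma 9.** Let $r\in\mathbb C^m$ satisfy $\max_n\max(|\operatorname{Re}r_n|,|\operatorname{Im}r_n|)=1$. In polynomial time one can compute integers $a_{n,l}$ with $|a_{n,l}|\le2Q$ such that the vector $Z$ with entries $Z_n=\sum_{l\in\mathbb Z/N}a_{n,l}\zeta^{-l}$ satisfies:

1. $\operatorname{dist}(r,\mathbb CZ)<1$;
2. $Z$ lies in every flat $U$ with $\operatorname{dist}(r,U)\le\theta$.

*Proof.* Put $w_{n,l}=\operatorname{Re}(\zeta^lr_n)$, so that $|w_{n,l}|\le\sqrt2$. Approximate these $D$ numbers within $\theta$ by bisection, and apply simultaneous approximation. We get integers with
$$1\le q\le Q,\qquad|a_{n,l}-qw_{n,l}|\le\delta+Q\theta=2\delta.$$
In particular $|a_{n,l}|\le\sqrt2\,Q+2\delta\le2Q$.

Since $N\ge3$, we have $\sum_l\zeta^{-2l}=0$, and therefore $\sum_lw_{n,l}\zeta^{-l}=Nr_n/2$. It follows that $|Z_n-qNr_n/2|\le2\delta N$. Hence $\|r-2Z/(qN)\|\le4\delta\sqrt m<1$, which proves the first claim.

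Now let $\operatorname{dist}(r,U)\le\theta$, and let $b$ be one of the forms (7) defining $U$. Then $|b(r)|\le M\theta$. For $c\in\mathbb Z/N$, consider the integer $\kappa_c=\sum_{n,l}b_{n,l}\,a_{n,l+c}$. Since $\sum_{n,l}b_{n,l}\,w_{n,l+c}=\operatorname{Re}(\zeta^cb(r))$, we have
$$|\kappa_c|\le QM\theta+2\delta M=3\delta M<1.$$
So every $\kappa_c$ is zero, and $b(Z)=\sum_c\kappa_c\zeta^{-c}=0$. Thus $Z\in U$. ∎

*Proof of Proposition 8.* Start with $W=\{0\}$ and repeat the following.

* Let $r$ be $y$ minus its orthogonal projection onto $W$. Put $\rho=\max_n\max(|\operatorname{Re}r_n|,|\operatorname{Im}r_n|)$.
* If $\rho\le\eta/\theta$, stop. Otherwise apply Lemma 9 to $r/\rho$ and replace $W$ by $W+\mathbb CZ$.

The vector $r/\rho$ is orthogonal to $W$ and has norm at least $1$. So the first claim of Lemma 9 shows that $Z\notin W$. Hence the loop produces vectors $Z^{(0)},\dots,Z^{(k-1)}$ with $k\le m$. When it stops, $\operatorname{dist}(y,W)\le\sqrt{2m}\,\rho\le C\eta$. Output
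$$Y=\sum_{i<k}g^iZ^{(i)},\qquad g=2MNQ+1.$$
Each $Z^{(i)}$ has $N^{O(1)}$ bits, whatever $y$ is, and each residual is computed directly from $y$ and these vectors. This gives the bounds on time and size.

Suppose $\operatorname{dist}(y,U)\le\eta$. We claim that $W\subseteq U$ throughout. If this holds at the start of a round that does not stop, then
$$\operatorname{dist}(r/\rho,U)=\operatorname{dist}(y,U)/\rho<\theta.$$
So the new $Z$ lies in $U$, which proves the claim. In particular $Y\in U$.

Now suppose $Y\in U$. Let $b$ be a form (7) defining $U$, and put $\beta_i=b(Z^{(i)})\in\mathcal O$. Then $\sum_ig^i\beta_i=0$, and all conjugates of each $\beta_i$ have modulus at most $2MNQ<g$. The first nonzero $\beta_i$, if there were one, would lie in $g\mathcal O$. Its norm would then have modulus at least $g^\varphi$, which is impossible. So all $\beta_i$ vanish. Hence $W\subseteq U$, and $\operatorname{dist}(y,U)\le C\eta$. ∎

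Define $\Gamma=M^N(C+1)$. Then $\Gamma=2^{O(m^2N^2)}$.

**Lemma 10.** Suppose that $\|y-Au\|\le\eta$ and that the columns of $A$ indexed by $J=\operatorname{supp}u$ are independent. Let $Y$ be given by Proposition 8. Then $Y=Au^*$ for a unique $u^*$ supported in $J$. The vector $u'$ that minimizes $\|y-Au'\|$ among vectors supported in $\operatorname{supp}u^*$ satisfies (1).

*Proof.* The first implication of Proposition 8 gives $u^*$. The second, applied to the flat spanned by the columns in $\operatorname{supp}u^*$, gives $\|y-Au'\|\le C\eta$. So $u-u'$ is supported in $J$, and $\|A(u-u')\|\le(C+1)\eta$.

If $J$ is empty we are done. Otherwise choose a nonsingular square submatrix of $A$ with column set $J$. Its determinant is a nonzero algebraic integer whose conjugates have modulus at most $M$. So the determinant has modulus at least $M^{1-\varphi}$. The cofactors have modulus at most $(m-1)!$. The inverse therefore has operator norm at most $m\,(m-1)!\,M^{\varphi-1}\le M^N$. This gives $\|u-u'\|\le\Gamma\eta$. ∎

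## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Since $N$ is prime, $\Omega$ is separated, and any $m$ columns of $A$ are independent. Compute $Y$ by Proposition 8. By Lemma 10, $Y=Au^*$ with $\operatorname{supp}u^*\subseteq\operatorname{supp}u$. By independence, $u^*$ is the only solution with at most $m/2$ nonzero entries.

Run Proposition 7 for each pair $(s,t)$ with $s+t=\lfloor m/2\rfloor$. At least one run succeeds, and every successful run returns $u^*$. Output the least-squares vector of Lemma 10. ∎

For Theorem 2 we need one more lemma. Its case $t=0$ is contained in [1, 17].

**Lemma 11.** Under the hypotheses of Theorem 2, $\Omega$ is regular. If $t\ge1$, it is separated.

*Proof.* Let $\Omega'\subseteq\Omega$ have size $2s$, and let $F'$ consist of the corresponding rows of $F$. Suppose $F'x=0$ with $\|x\|_0\le2s$. Then $(x,-Fx)$ lies in $\ker A$ and is a difference of two $(s,t)$-sparse vectors, so $x=0$. Thus any set $S$ of columns of $F'$ has rank $\min(2s,|S|)$.

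Let $q$ divide $N$, and let $c_r$ count the elements of $\Omega'$ congruent to $r$ modulo $q$. We claim that $\Omega'$ is *balanced*, meaning that these counts differ by at most one.

Otherwise there is an integer $c$ with $\min_rc_r<c<\max_rc_r\le N/q$. Take
$$S=\{j+kN/q:\ 0\le j<c,\ 0\le k<q\},$$
which has size $cq$. On the rows with $n\equiv r\pmod q$, column $j+kN/q$ is $\zeta^{rkN/q}$ times column $j$. So the columns in $S$ have rank at most $\sum_r\min(c_r,c)$. This is less than both $2s$ and $cq$, a contradiction.

Suppose $t=0$, so that $\Omega'=\Omega$. The exponent of $p$ in $\prod_{n<n'}(n'-n)$ is the sum of $\sum_r\binom{c_r}2$ over $q=p,p^2,\dots,N$. By balance, it equals the corresponding exponent for $\{0,\dots,m-1\}$. For that set the product is $\prod_{k<m}k!$. So $\Omega$ is regular by (2).

Suppose $t\ge1$ and that $\Omega$ is not separated. Let $C_1$ be a largest residue class of $\Omega$ modulo $p$, so $|C_1|\ge2$. Let $C_2$ be any other class, possibly empty. Form $\Omega'$ by deleting $2t$ elements, taking them first from $C_2$ and last from $C_1$.

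If $C_2$ ends up empty, then $C_1$ keeps $\min(|C_1|,2s)\ge2$ elements. Otherwise $C_1$ is intact and $C_2$ has lost at least two elements. In both cases $\Omega'$ is not balanced, a contradiction. So $\Omega$ is separated, and hence regular. ∎

**Proof of Theorem 2.** By Lemma 11, both Corollary 6 and Proposition 7 apply. Compute $Y$ by Proposition 8. The vector $u^*$ of Lemma 10 is the unique $(s,t)$-sparse solution of $Au^*=Y$, so Proposition 7 finds it. Output the least-squares vector of Lemma 10. ∎

## 6. Beyond uniqueness: proof of Theorem 3

We use the following result of Jeronimo [10, Theorem 1.1], which builds on work of Brakensiek, Chen, Putterman, Zhang and Zheng [2].

> Fix $\gamma\in(0,1)$. Let $p$ be prime, let $X\subseteq\mathbb F_p$ have size $n\ge n_0(\gamma)$, and let $1\le k\le(1-\gamma)n$. All words of $\mathrm{RS}(X,k)$ that agree with a given word in at least $k+\lceil\gamma n\rceil$ places can be listed deterministically in time $p^{O_\gamma(1)}$.

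By Corollary 6, Proposition 8 and Lemma 10, it suffices to list all solutions of $Au=Y$ with $\|u\|_0\le m-\varepsilon p$, for a given $Y\in\mathcal O^m$. We then output the least-squares vector on each listed support. All these solutions have entries in $K$.

We may assume $m\ge\varepsilon p$. We may also assume that $p$ is large in terms of $\varepsilon$, since otherwise we can try all supports. Put $\gamma=\varepsilon/4$ and $\sigma=\lceil\gamma p\rceil$, so that $2\sigma\le\varepsilon p$. Treat each pair $(s,t)$ with $s+t=\lfloor m-\varepsilon p\rfloor$ separately. Put $d=s+\sigma$. Then
$$d-s=\sigma,\qquad m-d-t\ge\sigma. \tag{8}$$
Set $H=T[\,F\mid\lambda^dI_m\,]$ and $h=TY$. After rescaling the error coordinates, our task is to list the $(s,t)$-sparse solutions of $Hu=h$.

**The reduced system.** By Lemma 4, $H$ has entries in $R$, and
$$\bar H=\begin{pmatrix}V&0\\ *&G\end{pmatrix},\qquad V=(j^k)_{0\le k<d,\;j\in\mathbb F_p}.$$
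Here $\ker V=\mathrm{RS}(\mathbb F_p,p-d)$ and $\ker G=\mathrm{RS}(\Omega,d)$. This has two consequences.

**(a)** The matrix $\bar H$ has no nonzero $(d,m-d)$-sparse kernel vector.

**(b)** For any $\xi\in\mathbb F_p^m$, all $(s,t)$-sparse solutions of $\bar Hw=\xi$ can be listed in time $p^{O_\varepsilon(1)}$. Let $\ell=p^{O_\varepsilon(1)}$ bound their number.

For (b), list decode the first block, and then list decode the second block for each result. By (8), the dimensions satisfy $1\le p-d\le(1-\gamma)p$ and $1\le d\le(1-\gamma)m$. The required agreements, $p-s$ and $m-t$, exceed these dimensions by at least $\sigma$. So the quoted theorem applies to both codes.

**The search.** Write a set of columns as $J=S\sqcup B$, where $S$ lies in the first block and $B$ in the second. Call $J$ *admissible* if $|S|\le s$ and $|B|\le t$. Run the following recursive procedure, starting from $J=\varnothing$.

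1. Choose a set $\mathcal I$ of $|J|$ rows such that $\bar H_{\mathcal I,J}$ is invertible. This is possible by (a).
2. Compute the vector $u_J$, supported in $J$, for which $r=h-Hu_J$ vanishes on $\mathcal I$.
3. If $r=0$, output $u_J$ and return.
4. Otherwise let $\xi$ be the reduction of $\lambda^{-v(r)}r$. For each $w$ listed by (b) such that $J\cup\operatorname{supp}w$ is admissible, recurse on $J\cup\operatorname{supp}w$.

In step 4, $\xi$ is nonzero and vanishes on $\mathcal I$. Since $\bar H_{\mathcal I,J}$ is invertible, $w$ cannot be supported in $J$. So the sets grow strictly, and the depth is at most $m$. Each call works directly from $h$ and takes polynomial time.

**Every solution is found.** Let $u$ be an $(s,t)$-sparse solution, and consider a call with $J\subseteq\operatorname{supp}u$. The vector $u-u_J$ is supported in $\operatorname{supp}u$, and $r=H(u-u_J)$. If $u=u_J$, then $u$ is output.

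Otherwise let $w$ be the reduction of $\lambda^{-v(u-u_J)}(u-u_J)$. By (a), $\bar Hw\ne0$. Hence $v(r)=v(u-u_J)$ and $\bar Hw=\xi$. So some child of this call is again contained in $\operatorname{supp}u$. Since the sets grow strictly, $u$ is eventually output.

**The number of calls.** At a call $J=S\sqcup B$, put $\alpha=d+1-|S|$ and $\beta=m-d+1-|B|$. Call a child *light* if it adds fewer than $\alpha/2$ elements to $S$ and fewer than $\beta/2$ elements to $B$. Otherwise call it *heavy*.

Each call has at most one light child. Indeed, if distinct $w$ and $w'$ both gave light children, then $w-w'$ would be a nonzero $(d,m-d)$-sparse kernel vector, contrary to (a).

The product $\alpha\beta$ never increases along a path, and a heavy step at least halves it. By (8) it always lies between $\gamma^2p^2$ and $p^2$. So a path has at most $2\log_2(1/\gamma)$ heavy steps. A call is determined by its depth together with the positions and choices of its heavy steps. The number of calls is therefore at most
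$$(m+1)(m\ell+1)^{2\log_2(1/\gamma)}=p^{O_\varepsilon(1)}.$$
This proves Theorem 3. ∎

## 7. Sharpness and limitations

The bound $m/2$ in Theorem 1 is optimal. Any $m+1$ columns of $A$ are dependent. Splitting a dependency gives two distinct vectors with the same image, each having at most $\lfloor m/2\rfloor+1$ nonzero entries.

No algorithm, efficient or not, can replace $\Gamma$ in Theorem 1 by $2^{o(p)}$. Take $s=\lfloor p/26\rfloor$, $\Omega=\{0,\dots,2s-1\}$ and $x_j=(-1)^j\binom{2s-1}j$. For $n\in\Omega$,
$$|\hat x(n)|=|1-\zeta^n|^{2s-1}\le(4\pi s/p)^{2s-1}\le2^{1-2s}.$$
The vector $x$ is a difference of two $s$-sparse signals. They are at distance at least $1$, while their samples are at distance at most $\sqrt{2s}\,2^{1-2s}$.

We have not optimized the exponent in $\Gamma$. Lengths with two or more distinct prime factors remain open: there $\zeta-1$ is a unit, and the construction of Section 3 does not apply.
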